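\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\oA}{\overline A}
\newcommand{\wP}{\widetilde P}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\oPic}{\overline{\operatorname{Pic}}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{saynum}[thm]{}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}{Example}

\begin{document}
\title{Compactified Picard varieties}
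\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\begin{saynum}
The jacobians of a family of nodal curves can be compactified over the base of the family itself, by the work of Oda--Seshadri \cite{OS}, Caporaso \cite{Ca} and Simpson \cite{Si}. Alexeev \cite{Al96,Al04} showed that the fibers are degenerate abelian varieties and found a canonical choice in degree $g-1$. This gave a geometric meaning to the extension of the Torelli map from $\overline M_g$ to a toroidal compactification of $A_g$. In particular, the limit of a family of jacobians is determined by the limit of the curves.
\end{saynum}

\begin{saynum}
In higher dimension $\overline M_g$ is replaced by the moduli spaces of stable varieties of Koll\'ar, Shepherd-Barron and Alexeev \cite{Ko}. One would like to have a universal compactified Picard variety over them.

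The moduli spaces of sheaves of \cite{AK,Si} are proper, but their construction does not control the dimension or the singularities of the fibers. Chowdhury \cite{Cho} studies a stability condition for line bundles aimed at this problem. Over a discrete valuation ring, semiabelian reduction of the Picard variety is treated by Chung \cite{Chu}. The general theory of degenerations \cite{Mu,Na,FC,AN} gives good fibers, but only after the base has been blown up. The limit it produces then depends on the direction from which a point of the base is approached.
\end{saynum}

\begin{saynum}
We show that no blowup is needed. Let $X\to S$ be a polarized family over a normal base, with normal general fiber, whose fibers are $S_2$ and at worst nodal in codimension one. We construct a canonical projective equidimensional compactification $\oPic_L(X/S)\to S$ of its Picard variety (Theorem \ref{main}). It is flat if $S$ is smooth. For any $S$, after a \emph{finite} base change it is a flat family of stable semiabelic varieties. The strata of a fiber are the cells of a periodic hyperplane arrangement given by the vanishing cycles (Theorem \ref{description}). The same construction compactifies Albanese and Prym varieties, and it gives the universal family asked for above over every normalized component whose general member is normal.
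\end{saynum}

\begin{saynum}
The other half of the theory of curves does not generalize. For every $q\ge2$ there is a component of the moduli of stable surfaces of irregularity $q$ whose period map extends to \emph{no} toroidal compactification of $A_q$ (Theorem \ref{notoroidal}). So the family $\oPic$ cannot be obtained by pulling back a family from one of them.
\end{saynum}

\begin{saynum}
Locally we use Mumford's construction \cite{Mu}. Its version for hyperplane arrangements goes back to \cite{OS} and is developed for graphs and regular matroids in \cite{CPS,DMS,EGFS}. Our arrangements need not be unimodular, so we include the proofs. Two further ingredients make the construction global. The first is that $X\to S$ is locally a product along every double locus with a nonzero vanishing cycle (Lemma \ref{product}). The second is a growth condition on theta functions which describes the local models without any choices (Lemma \ref{growth}).
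\end{saynum}

\begin{saynum}
We work over $\bC$, and varieties are irreducible, except for degenerate fibers. Two features of the theory of curves are not obtained. We do not describe $\oPic$ by a moduli functor of sheaves, and we do not treat nonnormal bases or families with nonnormal general fiber.
\end{saynum}

\section{Definition of $\oPic_L$}

Throughout, $S$ is a normal variety, $f:X\to S$ is flat and projective, and $L$ is relatively ample. The fibers are connected of pure dimension $n\ge1$ and \emph{demi-normal}: they are $S_2$, and smooth or double normal crossing outside a subset of codimension two. The general fiber is normal.

Fix a smooth dense open $S^\circ\subset S$ over which the fibers are normal, $R^1f_*\bZ$ is a local system and $\Pic^0(X/S)$ is an abelian scheme. We write $U^\circ=U\cap S^\circ$. Let $A\to\Pic^0(X/S)|_{S^\circ}$ be a homomorphism of abelian schemes with finite kernel, and let $q$ be the relative dimension of $A$.

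\begin{defn}\label{def}
Let $\cR_k$ be the sheaf on $S^{\rm an}$ whose sections over $U$ are the holomorphic sections $\vartheta$ of $\cM^k$ on $A|_{U^\circ}$ with
\[
\log\|\vartheta\|\le k\Phi+O(1).
\]
Put $\oA=\Proj\bigoplus_k\cR_k$, the sum being over the multiples of a sufficiently divisible integer. For $A=\Pic^0$ we denote it by $\oPic_L(X/S)$.
\end{defn}

Here $O(1)$ stands for a function which is bounded over $K\cap S^\circ$ for every compact $K\subset U$. The bundle $\cM$, its metric and the function $\Phi$ are as follows.

\begin{saynum}
For $b\in S^\circ$ we have $A_b=\Lambda_\bR/\Lambda$, with $\Lambda\subset H^1(X_b,\bZ)$. The form
\[
\omega(\alpha,\beta)=\alpha\cdot\beta\cdot L^{n-1}
\]
defines a polarization $\lambda$ and a flat metric $|v|^2=|\omega(v,iv)|$ on $A_b$. Let $\cM$ be the pullback of the Poincar\'e bundle by $(1,\lambda)$. It is symmetric, of class $2\omega$, and trivialized along the zero section. We give it the hermitian metric which has translation invariant curvature on the fibers and is compatible with this trivialization.
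\end{saynum}

\begin{saynum}\label{weight}
Let $s\in S$, and let $D$ be an $(n-1)$-dimensional component of the singular locus of $X_s$. Near a general point of $D$ the family has an equation $xy=t(b,z)$, where $z$ are coordinates along $D$. For $b$ close to $s$, evaluation on the circle $\{|x|=\delta,\ z=\text{const}\}$ gives a linear form
\[
u_D:\Lambda\to\bZ,
\]
defined up to sign. We call it the \emph{vanishing cycle} of $D$. Lemma \ref{product} will show that if $u_D\ne0$, then $t(b,z)$ is a unit times a function $t_D(b)$.

Write $\{c\}$ for the distance from a real number $c$ to $\bZ$. For $a,p\in A_b$ put
\[
\rho(a)=-\sum_{u_D\ne0}(L^{n-1}\cdot D)\,\log|t_D(b)|\;\{u_D(a)\}^2,
\]
\[
\Phi(p)=\max_{a\in A_b}\bigl(\rho(a)-2\pi\operatorname{dist}(a,p)^2\bigr).
\]
By the same lemma, the functions $\rho$ attached to different points $s$ agree up to $O(1)$. So do the functions $\Phi$, and $\cR_k$ is well defined. Multiplying both $\omega$ and $\rho$ by a positive integer replaces the algebra by a Veronese subalgebra and does not change $\oA$.
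\end{saynum}

Recall from \cite{Al02} that a \emph{stable semiabelic variety} is a connected, seminormal, equidimensional projective scheme with an action of a semiabelian variety of the same dimension, with finitely many orbits and with tori as stabilizers.

\begin{thm}\label{main}
$\oA$ is a normal algebraic variety, projective over $S$, which restricts to $A$ over $S^\circ$. Moreover:
\begin{enumerate}
\item All fibers of $\oA\to S$ have pure dimension $q$. If $S$ is smooth, the morphism is flat.
\item $A$ extends to a semiabelian scheme $G\to S$ which is open in $\oA$ and acts on it.
\item If $S_1$ is a normal variety and the image of $S_1\to S$ meets $S^\circ$, then the compactification for $X\times_SS_1$ is the normalization of the main component of $\oA\times_SS_1$.
\item There is a finite Galois cover $S'\to S$, with $S'$ normal, over which the compactification is flat. Its fibers are stable semiabelic varieties. They are reduced, Gorenstein and semi-log canonical, with trivial dualizing sheaf.
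\end{enumerate}
\end{thm}

The proof is in Section \ref{secdescription}. A semiabelian extension over a normal base is unique \cite[I.2.7]{FC}. So for $A=\Pic^0$ the group $G$ is $\Pic^0(X/S)$ whenever the latter is a semiabelian scheme.

\begin{cor}
Let $\cK$ be the normalization of an irreducible component of the moduli stack of stable varieties whose general member is normal. Then the universal Picard and Albanese varieties have canonical projective equidimensional compactifications over $\cK$. On every \'etale chart they have the properties in Theorem \ref{main}.
\end{cor}
\begin{proof}
Stable varieties are demi-normal. Take for $L$ a Cartier multiple of the canonical class. The construction is intrinsic and commutes with \'etale base change, so it descends to $\cK$. For the Albanese variety, use the isogeny to $\Pic^0$ given by the least positive integral multiple of $\lambda^{-1}$.
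\end{proof}

\begin{cor}
To each $s\in S$ there corresponds a stable semiabelic variety $P_s$ with the following property. Along every smooth curve germ which maps to $(S,s)$ and meets $S^\circ$, the compactification has central fiber $P_s$ after a sufficiently ramified base change.
\end{cor}
\begin{proof}
Lift the germ to $S'$. The pullback of the flat family is normal, so by (3) it is the compactification. The fibers over the points of $S'$ above $s$ are permuted by the Galois group.
\end{proof}

\begin{rem}
If the general fiber of $f$ is an abelian variety, the theorem gives an equidimensional dual fibration over the same base. If $f$ is a family of admissible covers and $A$ is a Prym variety, it gives a limit independent of the direction, although the Prym map itself need not extend \cite{FS,CGHL}.
\end{rem}

\section{Curve sections and periods}

\begin{saynum}\label{PL}
First let $X=C$ be a family of curves. The loci $D$ are the nodes $e\in E$ of $C_s$, with equations $xy=t_e$ over a small neighborhood $U$ of $s$. Near $s'\in U$, the terms of $\rho$ with $t_e(s')\ne0$ are bounded. Thus $\rho$ is well defined up to $O(1)$.

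Let $\delta_e$ be the vanishing cycle as a form on all of $H^1(C_b,\bQ)$, so that $u_e=\delta_e|_\Lambda$. We use two classical facts, see \cite{Na} and \cite[\S2.3]{EGFS}.
\begin{enumerate}
\item Along an arc through $s$, the logarithm $\nu$ of the monodromy satisfies
\[
\nu(\alpha)\cdot\beta=\pm\sum_e\operatorname{ord}(t_e)\,\delta_e(\alpha)\delta_e(\beta).
\]
Its image $W$ is the isotropic subspace spanned by the classes dual to the $\delta_e$.
\item Take a rational symplectic basis whose first half spans a subspace containing $W$. On the versal deformation, and hence on $U$, the period matrix is $\frac1{2\pi i}\sum\delta_e^2\log t_e$ plus a holomorphic matrix. At $s$, the imaginary part of the holomorphic matrix is positive definite on the common kernel of the $\delta_e$.
\end{enumerate}
\end{saynum}

\begin{saynum}
Now let $n$ be arbitrary. Zariski locally on $S$, embed $X$ in $\bP^d\times S$ by $L^m$. Let $\Sigma\subset S\times(\bP^{d*})^{n-1}$ be the open set of pairs $(s,\sigma)$ for which $X_s\cap\sigma$ is a nodal curve along which $X_s$ is Cohen--Macaulay. By Bertini's theorem $\Sigma\to S$ is surjective, and its fibers are irreducible.

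The sections form a flat, generically smooth family $C\to\Sigma$. They are connected, because a connected $S_2$ scheme is connected in codimension one. By the Lefschetz theorem, $H^1(X_b,\bZ)$ embeds in the cohomology of a smooth section, and the cup product there restricts to $m^{n-1}\omega$. So the pullback of $A$ maps to the jacobian of $C$ with finite kernel, and \ref{PL} gives a function $\rho_C$ on it.
\end{saynum}

\begin{lem}\label{product}
If $u_D\ne0$, then near a general point of $D$ the family is isomorphic over $S$ to $\{xy=t_D\}\times\bC^{n-1}$, where the ideal $(t_D)\subset\cO^{\rm an}_{S,s}$ depends only on $D$. The functions $\rho$ of \ref{weight} agree up to $O(1)$, and over all of $\Sigma$ we have
\[
\rho_C=m^{n-1}\rho+O(1).
\]
\end{lem}
\begin{proof}
Take a small neighborhood $U\times V$ of $(s,\sigma)\in\Sigma$, with $V$ a polydisc, and a node $e$ of $X_s\cap\sigma$. Suppose that $t_e$ vanishes at a point of $U^\circ\times V$. Along a general arc through that point the monodromy on $\Lambda$ is trivial, since $\Lambda$ is a local system on $U^\circ$. By \ref{PL}(1), a positive combination of squares, with $u_e^2$ among them, is zero on $\Lambda$. Hence $u_e=0$.

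So if $u_e\ne0$, every component of the divisor of $t_e$ has the form $Z\times V$. Then $t_e(b,\sigma')/t_e(b,\sigma)$ has trivial divisor, and it is a unit because $U\times V$ is normal. The form $u_e$ is a flat section of $\Lambda^*$, so it also comes from $U^\circ$. Thus, up to $O(1)$, $\rho_C$ is pulled back from $A|_{U^\circ}$. The germ at $s$ of the resulting function, modulo $O(1)$, is locally constant in $\sigma$. Since $\Sigma_s$ is connected, $\rho_C$ descends to $S$ modulo $O(1)$.

To compute it, take $\sigma$ general. The nodes are then the points of $D\cap\sigma$, and there are $m^{n-1}(L^{n-1}\cdot D)$ of them for each $D$. At one of them, choose the coordinates $z$ to be affine linear equations of $\sigma$. Then $t(b,z)$ is the function $t_e$ for the sections parallel to $\sigma$. If $u_D\ne0$, it is therefore a unit times a function of $b$, and the unit can be absorbed in $x$. The ideal of this function is determined by the singular subscheme of $f$. It is locally constant on a dense open subset of $D$, hence constant, and so is $\pm u_D$. This gives the formula.
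\end{proof}

\begin{rem}\label{reduction}
Fix $s$ and a general $\sigma$. Over a Zariski neighborhood of $s$, the lemma shows that $X$ and the family of curves $X\cap\sigma$ define the same $\oA$. Given a base change as in \ref{main}(3), we can also take $X\cap\sigma$ smooth over a general point of the image. \emph{So until the end of the proof of Theorem \ref{main} we may assume that $X=C$ is a family of curves}, with $A$ mapping to its jacobian.
\end{rem}

\begin{lem}\label{periods}
Near $s$ there is a primitive Lagrangian sublattice $N\subset\Lambda$, fixed by the monodromy and annihilated by all the $u_e$, with the following property. Put $Y=\Lambda/N$ and $M=N^*$, so that $\omega$ embeds $Y$ in $M$ with finite index. Put $T=N_\bC/N$. Then over $U^\circ$
\[
A_b=T/\iota(Y),\qquad \iota(y)=\Omega y+\varepsilon(y),\qquad
\Omega=\Omega_0+\frac1{2\pi i}\sum_eu_e^2\log t_e .
\]
Here $\varepsilon:Y\to T$ is a constant homomorphism with finite image, and $\Omega_0$ is a symmetric form on $M_\bC$, holomorphic on $U$. After rescaling the $t_e$ and shrinking $U$, we have $\im\Omega_0>0$ and $|t_e|<1$.
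\end{lem}
\begin{proof}
The operator $\nu$ of an arc preserves $\Lambda_\bQ$ and its orthogonal complement. So its image $W$ is the sum of its intersections with these two spaces. In each of the two, enlarge the intersection to a Lagrangian subspace and choose a Lagrangian complement. Let $N$ be the intersection of the first Lagrangian with $\Lambda$. It is orthogonal to $W$, so it is killed by the $\delta_e$ and fixed by the monodromy.

In a basis adapted to these choices the period matrix of $C_b$ is block diagonal, and $\Omega$ is its first block. The term $\varepsilon$ comes from the projection $\Lambda\to N_\bQ$ along the complement. Now apply \ref{PL}(2). Replacing every $t_e$ by $ct_e$ adds $\frac{\log c}{2\pi}\sum u_e^2$ to $\im\Omega_0$, which makes it positive definite for $c\gg0$.
\end{proof}

\section{Comparison with Mumford's construction}

We keep the notation of Lemma \ref{periods} and put $\ee(c)=\exp(2\pi ic)$.

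\begin{saynum}\label{roots}
Let $r$ be the exponent of the cokernel of $\omega:\Lambda\to\Lambda^*$. Then $rM\subset Y$, and so $ru_e\in N$. Let $U'$ be the normalization of the branch of $\{w_e^r=t_e,\ e\in E\}$ given by our choice of logarithms. It is a finite Galois cover of $U$ with group $\Gamma\subset\mu_r^E$, and it has one point over $s$.
\end{saynum}

\begin{saynum}\label{toric}
The hyperplanes $u_e\in\frac12+\bZ$ divide $M_\bR$ into \emph{cells}. There are finitely many cells modulo $Y$, and each closed cell is the product of a rational polytope and the space $\bigcap\ker u_e$. The function
\[
\psi(c)=\max_{j\in\bZ}\Bigl(jc-\frac{j^2}2\Bigr)=\frac{c^2-\{c\}^2}2
\]
is convex and satisfies $\psi(c+j)=\psi(c)+jc+j^2/2$. Consider
\[
\Pi=\{(x,h)\in M_\bR\times\bR^E:\ h_e\ge r\psi(u_e(x))\text{ for all }e\}.
\]
Its normal fan defines a toric variety $Z$, locally of finite type, with a map $w:Z\to\bC^E$. The rays of the fan are generated by the vectors
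\[
v_{e,j}=(-jru_e,\mathbf 1_e)\in N\oplus\bZ^E .
\]

The slopes of the functions $r\psi\circ u_e$ are integral. Hence the ring of each chart is a free $\bC[w]$-module, with one lowest monomial for each element of $M$. Modulo $w$, the product of two lowest monomials is again a lowest monomial if they lie over a common cone of linearity, and is zero otherwise. Thus $Z\to\bC^E$ is flat and its central fiber is reduced. This fiber has one $T$-orbit for each cell. The character lattice of the orbit consists of the elements of $M$ parallel to the cell, so the stabilizer is a subtorus.

The toric boundary of $Z$ is the divisor of $\prod w_e$. Therefore $Z$ is Gorenstein, and the invariant volume form of $T$ generates its relative dualizing sheaf. The toric pair is log canonical, so by repeated adjunction the central fiber is semi-log canonical, and in particular seminormal. Any other fiber is isomorphic to the central fiber for a subset of $E$.

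Put $\wP=Z\times_{\bC^E}U'$. It is flat over a normal space, with reduced Cohen--Macaulay fibers and smooth general fiber, so it is normal. Translation by $\iota(y)$ extends to $\wP$. Indeed, it is the composition of the translation by $\Omega_0y+\varepsilon(y)$ and the toric automorphism $v_{e,j}\mapsto v_{e,j-u_e(y)}$.
\end{saynum}

\begin{saynum}
Choose $k$ so divisible that $k\varepsilon=0$ and that $2k$ times each closed cell is a normal lattice polyhedron. Put $M_k=\frac1{2k}M$. The line bundle $\cL$ on $\wP$ defined by $2k\Pi$ is generated by the sections
\[
\xi_x=\ee\bigl(k\Omega_0(x,x)+2k\langle x,z\rangle\bigr)\prod_ew_e^{2kr\psi(u_e(x))},\qquad x\in M_k,
\]
where $z\in T$. Each set $\{\xi_{x_0}\ne0\}$ is an affine chart over $U'$, and finitely many of the ratios $\xi_x/\xi_{x_0}$ generate its ring. The functional equation of $\psi$ gives
\begin{equation}\label{auto}
\xi_x(z+\iota(y))=\zeta_{x,y}\,\chi_y(z)\,\xi_{x+y}(z),\qquad
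\chi_y(z)=\ee\bigl(-k\Omega(y,y)-2k\langle y,z\rangle\bigr),
\end{equation}
where $\zeta_{x,y}$ is a root of unity. So the cocycle $\chi_y$ lifts the action of $Y$ to $\cL$. On $A$ it defines a symmetric bundle of class $2k\omega$, trivialized along $z=0$. This differs from $\cM^k$ by a bundle of order at most two. After doubling $k$, it is $\cM^k$.
\end{saynum}

\begin{lem}\label{quotient}
$Y$ acts on $\wP$ freely and properly discontinuously. The quotient $P=\wP/Y$ is proper over $U'$, and $\cL$ descends to a relatively ample bundle on it.
\end{lem}
\begin{proof}
On a compact subset of the chart $\xi_{x_0}\ne0$ we have
\[
|\xi_x/\xi_{x_0}|\le\exp(-c|x|^2+C|x|+C)
\]
for some $c,C>0$. To see this, replace the functions $\psi\circ u_e$ by their tangent cones at $x_0$. This only lowers the exponents of the $w_e$, and $|w_e|<1$. The monomial obtained is a product of $O(|x|+1)$ generators of the chart. The remaining factor has Gaussian decay because $\im\Omega_0>0$.

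Hence
\[
\mu=\sum x|\xi_x|^2\Big/\sum|\xi_x|^2
\]
is a continuous map $\wP\to M_\bR$. By \eqref{auto} it satisfies $\mu(y\cdot p)=\mu(p)-y$, which proves the first statement.

At each point the maximum of $|\xi_x|$ is attained at some $x_0$. Using $Y$, we can move $x_0$ into a fixed set of representatives of the finite group $M_k/Y$. The set where $|\xi_x/\xi_{x_0}|\le1$ for all $x$ is proper over $U'$. So $P$ is proper.

Finally, $(\sum|\xi_x|^2)^{-1}$ is a $Y$-invariant metric on $\cL$. Its potential $\log\sum|\xi_x/\xi_{x_0}|^2$ converges on the ambient affine space of the chart, by the same estimate. It is strictly plurisubharmonic along the fibers, because the ratios include $1$ and a set of coordinates. By the Kodaira--Grauert embedding theorem $\cL$ is ample on the fibers, hence relatively ample.
\end{proof}

The next lemma recovers $P$ from Definition \ref{def}. It shows that the choices of $N$, of the complements and of the equations $t_e$ do not matter.

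\begin{lem}\label{growth}
A holomorphic section $\vartheta$ of $\cM^k$ over the preimage of $U^\circ$ extends to a section of $\cL$ on $P$ if and only if $\log\|\vartheta\|\le k\Phi+O(1)$.
\end{lem}
\begin{proof}
Since $P$ is normal and proper over $U'$, the section extends if and only if it is bounded, locally over $U'$, in a continuous metric on $\cL$. One such metric is $|\vartheta|/\max_x|\xi_x|$. So it is enough to prove that
\[
\max_x\log\|\xi_x\|=k\Phi+O(1).
\]

Put $l_e=-\log|t_e|$, $B_0=\im\Omega_0$ and $B=\im\Omega=B_0+\frac1{2\pi}\sum l_eu_e^2$. Write $\im z=-Bp$ with $p\in M_\bR$. The metric of $\cM^k$ is $\|\vartheta\|=|\vartheta(z)|\exp(-2\pi kB(p,p))$. Using $2\psi(c)=c^2-\{c\}^2$ and completing the square, we obtain $\log\|\xi_x\|=kF(x)$, where
\[
F(x)=\sum_el_e\{u_e(x)\}^2-2\pi B(x-p,x-p).
\]

The point $z$ lies over $-p$ under the projection $A_b\to M_\bR/Y$. The function $\rho$ is even and factors through this projection, and the quotient of the flat metric is $B$. Therefore $\Phi(z)=\max_{x\in M_\bR}F(x)$.

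It remains to compare the maxima over $M_\bR$ and over $M_k$. On each closed cell the function $F(x)+2\pi B_0(x,x)$ is affine. Any point $x$ of the cell is a convex combination $\sum c_ix_i$ of points of $M_k$ in the same closed cell, at uniformly bounded distance from $x$. Then
\[
\sum c_iF(x_i)=F(x)-2\pi\sum c_iB_0(x_i-x,x_i-x)\ge F(x)-O(1).\qedhere
\]
\end{proof}

\section{Description of $\oPic_L$}\label{secdescription}

\begin{thm}\label{description}
In the setting of Theorem \ref{main}, the $G_s$-orbits in $\oA_s$ correspond bijectively to the cells, modulo $\Lambda$, of the arrangement
\[
u_D\in\tfrac12+\bZ\qquad\text{in }\Lambda_\bR .
\]
The correspondence preserves the closure relations and the codimension. The same holds for the fibers over $S'$.
\end{thm}

For $A=\Pic^0$, the torus $\Lambda_\bR/\Lambda$ parametrizes the topologically trivial unitary local systems of rank one on a nearby fiber. The walls consist of the local systems with holonomy $-1$ around a vanishing cycle. We give some examples before the proof.

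\begin{example}
If all the $u_D$ vanish, for instance if $X_s$ is normal, there is one cell and the fiber is an abelian variety.
\end{example}

\begin{example}
Let $A$ be the jacobian of a family of curves. Then $r=1$, and no base change is needed. The $u_e$ are the coordinates on the first homology of the dual graph. The arrangement is the one of \cite{OS} for $\phi=0$; for degree $g-1$ the walls are $u_e\in\bZ$ instead \cite{Al96}. For two curves meeting in three points, the cells of top dimension are a hexagon and two triangles.
\end{example}

\begin{example}\label{four}
Let $q=2$, and let the vanishing cycles be
\[
x_1,\quad x_2,\quad x_1+x_2,\quad x_1-x_2 .
\]
This system is not unimodular, so it does not come from a jacobian. It does come from a stable surface, as we will see in \ref{surface}. Modulo translations there are a square, four triangles, eight edges and three vertices. So the fiber has five components, eight one-dimensional orbits and three fixed points.
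\end{example}

\begin{proof}[Proof of \ref{main} and \ref{description}]
By \ref{reduction} we may assume that $X=C$ is a family of curves.

\emph{The local model.} The periods $\iota(y)$ are single-valued on $U^\circ$. So the action of $\Gamma$ on $(\wP,\cL)$, which scales the $w_e$ and fixes $z$, commutes with $Y$. By Lemma \ref{growth}, $\cR_k|_U$ is the sheaf of $\Gamma$-invariants in the direct image of $\cL$, and the same holds for all multiples of $k$. Hence
\[
\oA|_U=P/\Gamma .
\]
This proves that $\oA$ is a normal analytic space, locally projective over $S$, with fibers of pure dimension $q$.

Take $k$ large, so that the direct image of $\cL$ on $U'$ is free. Near the fixed point it has a basis of eigenvectors for the abelian group $\Gamma$. So $\cR_k$ is a direct sum of eigensheaves of $\cO_{U'}$. These are reflexive of rank one on $U$, and therefore free when $U$ is smooth. This proves (1).

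\emph{The group and its orbits.} The chart of the open cell containing $0$ is $T\times U'$. Its image in $P/\Gamma$ is a smooth group $G$ over $U$ with fibers $T/\iota(Y_b)$, where
\[
Y_b=\{y\in Y:\ u_e(y)=0\text{ whenever }t_e(b)=0\}.
\]
Such a fiber is an extension of an abelian variety by the subtorus spanned by these $u_e$. The action of $T$ on $\wP$ gives an action of $G$ on $\oA|_U$.

These groups glue. Indeed, the Lie algebra of $G$ is the normal bundle of the zero section of $\oA$. Its action is determined by the restriction to $A$, and $G$ is the orbit of the zero section.

The stabilizer in $Y$ of any cell is $Y_s$, and $\Gamma$ preserves each toric stratum. The description of the orbits in \ref{toric} now gives (2) and Theorem \ref{description}. It also shows that the fibers of $P\to U'$ have all the properties listed in (4).

\emph{Base change.} Let $U_1\to U$ be a local piece of $S_1\to S$. The data of Lemma \ref{periods} pull back to data of the same kind on $U_1$. The cover $U_1'$ maps to $U'$, and the model over it is $P\times_{U'}U_1'$. Its quotient by the Galois group of $U_1'/U_1$ is normal, and it maps finitely and birationally onto the main component of $\oA\times_UU_1$. This proves (3).

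\emph{The finite cover.} The functions $t_e$ can be chosen algebraic on finitely many \'etale charts $S_i$ covering $S$. The integer $r$ is independent of the point. Let $S'$ be the normalization of $S$ in a finite Galois extension containing all the fields $\bC(S_i)(t_e^{1/r})$. Near any point of $S'$, each $t_e$ is an $r$-th power. So the cover \ref{roots} is trivial there, and the compactification is $P$ itself. This proves (4).

\emph{Algebraicity.} If $S$ is projective, one value of $k$ works everywhere. Then $\oA$ has an ample line bundle and is a projective variety. The complement of $G$ is a closed analytic subset, hence algebraic. The identification with $A$ over $S^\circ$ is algebraic, because holomorphic homomorphisms of abelian schemes over a smooth variety are algebraic \cite[4.4.3]{De}. A holomorphic map of normal varieties which is rational is a morphism. This applies to the action of $G$, and also to the Galois actions and descent data below.

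For general $S$ we may work \'etale locally, since descent is effective for polarized schemes. So assume that $S$ is affine and that $C$ has sections making it a stable pointed curve. The stack of such curves has a finite cover by a projective scheme. Hence there is a finite normal Galois cover $S_1\to S$, open in a normal projective variety $S_2$, such that $C\times_SS_1$ extends to a family of nodal curves over $S_2$. The compactification over $S_2$ is algebraic, and so is its restriction to $S_1$. By Definition \ref{def}, $\oA$ is the quotient of this restriction by the Galois group.
\end{proof}

\section{A stable surface corresponding to an arrangement}

For jacobians only the arrangements of graphs occur. For surfaces there is no such restriction, and this obstructs the extension of the period map.

\begin{saynum}\label{surface}
Let $q\ge2$, and let $u_e$, $e\in E$, be finitely many primitive linear forms on $Y=M=\bZ^q$. Carry out \ref{toric}--\ref{quotient} with $r=1$, $\varepsilon=0$ and $\Omega_0=i\cdot\mathrm{Id}$, over a polydisc $\Delta^E$ with coordinates $t_e$. We obtain a flat projective family $P\to\Delta^E$ whose general fiber is a principally polarized abelian variety.

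Take $\cL$ relatively very ample. Cut $P$ by $q-2$ general sections of $\cL$, and let $X$ be the double cover of the result branched along a general section of $\cL^2$. By Bertini's theorem the central fiber is semi-log canonical and the general fiber is smooth. The dualizing sheaf is the pullback of $\cL^{q-1}$. So after shrinking the polydisc, $X$ is a family of Gorenstein stable surfaces.

By the Lefschetz theorems for ample divisors and for double covers branched along them, $H^1(X_b,\bZ)=H^1(P_b,\bZ)$ for general $b$. Thus $\Pic^0(X_b)\simeq P_b$, and the canonical class induces a multiple of the principal polarization. The double curves of $X_0$ lie over the codimension one strata of $P_0$, and each such stratum contributes. Their vanishing cycles are the given forms $\pm u_e$.
\end{saynum}

\begin{thm}\label{notoroidal}
For every $q\ge2$ there is a component of the moduli of stable surfaces, with normalization $\cK$, whose general member is smooth with principally polarized Picard variety of dimension $q$, and such that the period map $\cK\dashrightarrow A_q$ does not extend to a morphism to any toroidal compactification of $A_q$.
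\end{thm}
\begin{proof}
Apply \ref{surface} to the four forms of Example \ref{four}, viewed as forms on $\bZ^q$. Take a component containing the image of $\Delta^4$. Suppose that the period map extends to the compactification given by an admissible fan.

A finite cover of $\Delta^4$ lifts to $\cK$. So the period map of $P$ extends over this cover, and hence over the smooth space $\Delta^4$. A period map on a polydisc with unipotent monodromy extends only if its monodromy cone lies in a cone of the fan (\cite{Na}, \cite[\S2]{CGHL}). In our case the monodromy cone is
\[
\sigma=\bigl\langle x_1^2,\ x_2^2,\ (x_1+x_2)^2,\ (x_1-x_2)^2\bigr\rangle .
\]
Let $\tau$ be the smallest cone of the fan containing $\sigma$. The relative interior of $\sigma$ lies in that of $\tau$.

Let $\gamma\in GL_q(\bZ)$ be the substitution $x_1\mapsto x_1+x_2$. Both $\sigma$ and $\gamma\sigma$ are three-dimensional and contain the three independent forms $x_1^2$, $x_2^2$ and $(x_1+x_2)^2$. So their relative interiors meet, and therefore $\gamma\tau=\tau$. Then $\tau$ contains $(x_1+jx_2)^2$ for every $j\in\bZ$. Each of these forms spans an extremal ray of the cone of semipositive forms, hence an extremal ray of $\tau$. This is impossible, because $\tau$ is polyhedral.
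\end{proof}

\end{document}
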